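\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmo}{\mathrm{o}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Embedded Bryant Surfaces of Small Flux]
{Embedded Bryant Surfaces of Small Flux are Desingularized Horosphere Packings}
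\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the gluing constructions of Traizet and of Kapouleas. A properly embedded Bryant surface of finite topology whose ends have small total growth consists of almost exact horospheres, one for each end, joined by single catenoidal necks. Its genus is then at most linear in its number of ends. The smallness threshold is universal: no bound on the topology is assumed. The same local description holds, with spheres, for constant mean curvature surfaces in Euclidean space. We also obtain area estimates that are independent of the genus, and we show that the fluxes of the ends of any properly embedded Bryant surface of finite topology are sums of pairwise attractions.
\end{abstract}

\maketitle

\section{Introduction}

A Bryant surface is a surface of mean curvature one in hyperbolic space $\h^3$ (\cite{bryant}). Collin, Hauswirth and Rosenberg (\cite{chr}) proved that a properly embedded one of finite topology has finite total curvature and that, unless it is a horosphere, all its ends are asymptotic to catenoid cousins. Such an end has a growth $1-\mu$ (S\'a Earp and Toubiana, \cite{toubiana}) and an axis (Daniel, \cite{daniel}). Daniel expressed the flux of Killing fields through the end in terms of these data. He then used the balancing formula to locate the axes of surfaces with two or three ends.

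Many embedded examples come from gluing. It was suggested in \cite{chr} that tangent horospheres could be joined by small necks, as Kapouleas (\cite{kapouleas}) had done with spheres in $\R^3$. This was carried out by Pacard and Pimentel (\cite{pacard}) and, for all finite connected horosphere packings, by Traizet (\cite{traizet}). The ends of Traizet's surfaces have small flux. In the opposite direction, the structure theory of Korevaar and Kusner in $\R^3$ (\cite{kk}) gives area estimates that depend on the genus and on the number of ends.

In this paper, we show that the flux of the ends controls the whole surface, whatever its topology. Let $m(\Sigma)$ be the sum of the weights of the ends, a catenoidal end having weight $\pi(1-\mu^2)$. Our main result is that a properly embedded surface with $m(\Sigma)$ small is everywhere close to a packing, with one catenoidal neck or none at each point of contact (theorem \ref{structure}). It holds for Bryant surfaces, for mean curvature $H>1$ in $\h^3$, and for $H>0$ in $\R^3$. For Bryant surfaces we deduce a global description (theorem \ref{global}). There are universal constants $\varepsilon$ and $C$ such that, if the $N$ ends have total growth less than $\varepsilon$, then the surface consists of $N$ almost horospherical planes joined along a simple graph, and its genus is at most
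$$\min\left(\frac{(N-1)(N-2)}{2},\,CN\right).$$

Two further results need no smallness assumption. The area of $\Sigma$ in any unit ball is at most $C(1+m(\Sigma))$, so it is bounded in terms of the number of ends alone (theorem \ref{areathm}). Moreover the balancing formula can be strengthened: the flux polynomial of each end is a sum of attractions by the other ends, with nonnegative symmetric coefficients (theorem \ref{attraction}).

The flux is a surface tension minus a pressure, so its smallness does not directly bound either term. We therefore represent it by a nonnegative tensor-valued measure built from the distance function to the surface. This is in the spirit of the proof of Alexandrov's theorem by Montiel and Ros (\cite{montiel}). It gives convergence to a packing with multiplicity one; compare the result of Ciraolo and Maggi (\cite{ciraolo}) for closed surfaces of almost constant mean curvature. It remains to rule out clusters of handles at the points of contact. We do this by combining the balancing formula with Schoen's reflection argument (\cite{schoen}) at the scale of the cluster (proposition \ref{neck}). This step is the analogue, for umbilical limits and without any genus bound, of conjecture 12.1 of Meeks and Tinaglia (\cite{mt}).

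\section{Preliminaries and notations}

The ambient space $M$ is $\R^3$ or $\h^3$. Its curvature is $c\in\{0,-1\}$ and its metric is $I$. We fix $H>0$ with $H^2+c\geqslant0$, mean curvature being the average of the principal curvatures. Let $(\sn,\cs)$ be $(t,1)$ if $c=0$ and $(\sinh t,\cosh t)$ if $c=-1$, and set
$$k=\frac{\cs}{\sn},\qquad w=\sn\cdot(\cs-H\sn).$$
Define $R\in(0,\infty]$ by $k(R)=H$, so that $R=\infty$ exactly for Bryant surfaces. The function $w$ is positive and bounded on $(0,R)$.

An $H$-ball is an open ball of radius $R$, or an open horoball if $R=\infty$. A packing is a family, possibly empty, of disjoint $H$-balls. Distinct points of contact of a packing are at distance at least some $r_0=r_0(H)>0$.

In the sequel, $\Sigma$ is a connected properly embedded surface of finite topology and mean curvature $H$. We denote by $\Omega$ its mean convex side and by $\nu$ the unit normal pointing into $\Omega$. We set $t=\dist(\cdot,M\setminus\Omega)$; then $t\leqslant R$. Our results are trivial for spheres and horospheres, which we leave aside.

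The flux of a Killing field $Y$ through a curve $\Gamma\subset\Sigma$ with conormal $\eta$ is
$$\int_\Gamma\la\eta,Y\ra-2H\int_K\la n,Y\ra,$$
where $\partial K=\Gamma$ and $n$ is the corresponding normal to $K$. It is a homology invariant (\cite{kks}, \cite{kkms}). Each of the $N$ ends of $\Sigma$ is asymptotic to a Delaunay surface (\cite{kks}, \cite{kkms}) or to a catenoid cousin (\cite{chr}). The flux through the $j$-th end is
\begin{equation}\label{endflux}
\varphi_j(Y)=m_j\la Y,T_j\ra,
\end{equation}
where $T_j$ is the unit tangent to its axis, pointing towards the end. For Bryant surfaces this is Daniel's formula (\cite{daniel}), with $m_j=\pi(1-\mu_j^2)$. We call $m_j$ the weight of the end; it is bounded above by a constant depending only on $H$. We set
$$m(\Sigma)=m_1+\dots+m_N.$$
In $\h^3$ the axis is denoted $(\cA_j,\cB_j)$, where $\cB_j$ is the asymptotic boundary of the end.

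In $\R^3$, $\Omega$ stays at bounded distance from the half-axes, since $t\leqslant R$. In $\h^3$, its asymptotic boundary consists of the points $\cB_j$. Otherwise $\Omega$ would contain a horoball centred at another point, and enlarging it until it touches $\Sigma$ would contradict the maximum principle. Hence, if a vector field $Z$ equals a Killing field $Y_j$ on $\bar\Omega$ near the $j$-th end for every $j$, the divergence theorem gives
\begin{equation}\label{firstvar}
\int_\Sigma\dv_\Sigma Z-2H\int_\Omega\dv Z=\sum_j\varphi_j(Y_j).
\end{equation}

If $X$ is a symmetric form on a Euclidean space, then $\cof X$ is the symmetric form whose value on a unit vector $\xi$ is $\det(X|_{\xi^\perp})$. We write
$$X\times X'=\frac{\rmd}{\rmd r}\Big|_{r=0}\cof(X+rX').$$
In dimension three, $\tr(X\times X')=\tr X\tr X'-\tr(XX')$.

\section{The stress of the distance function}

\subsection{Smooth functions}

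For a smooth function $u$ on an open subset of $M$, set $\Theta=I-\rmd u\otimes\rmd u$ and
$$A=\cs(u)\Theta-\sn(u)\nabla^2u,\qquad B=c\sn(u)\Theta+\cs(u)\nabla^2u.$$
We call $S[u]=-A\times(B+HA)$ the stress of $u$. Note that $S[0]=-2HI$.

\begin{lemma}\label{smooth}
The tensor $S[u]$ is divergence free. Where $u>0$ we have
\begin{equation}\label{stress}
S[u]=2w(u)\cof P-P\times\Theta,\qquad P=k(u)\Theta-\nabla^2u.
\end{equation}
Moreover
\begin{equation}\label{trace}
\tr S[u]=\dv\dv\big(w(u)(\rmd u\otimes\rmd u-|\rmd u|^2I)\big)-2\Delta(w(u))+e(u,|\rmd u|^2),
\end{equation}
where $e(\cdot,p)=2(w''+cw)p-(6-4p)\cs\cdot(c\sn+H\cs)$.
\end{lemma}

\begin{proof}
For any function $f$, $\nabla^2f+cfI$ is a Codazzi tensor. Taking $f=\int_0^u\sn$ and $f=\sn(u)$, we get $I-A$ and $B$. The cofactor of a Codazzi tensor is divergence free (\cite{reilly}). Applying this to $A+r(B+HA)$ proves the first assertion.

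Formula (\ref{stress}) follows from $A=\sn(u)P$ and $\cs(u)A+\sn(u)B=\Theta$.

Expanding the definition, we find
$$S[u]=w\,\nabla^2u\times\nabla^2u-w'\,\Theta\times\nabla^2u-\cs\cdot(c\sn+H\cs)\,\Theta\times\Theta.$$
Let $V=\dv(\rmd u\otimes\rmd u-|\rmd u|^2I)$. The traces of the three products are $\dv V+2c|\rmd u|^2$ (by Bochner's formula), $2\Delta u-\la V,\nabla u\ra$ and $6-4|\rmd u|^2$. Since $wV=\dv(w(\rmd u\otimes\rmd u-|\rmd u|^2I))$, we obtain (\ref{trace}).
\end{proof}

\subsection{Semiconcave functions}

The function $t$ is locally semiconcave in $\Omega$, with constants depending only on a lower bound for $t$. Its superdifferential $\partial^+t(x)$ is the convex hull of the velocities at $x$ of the shortest unit speed geodesics from $\Sigma$ to $x$. We refer to \cite{cannarsa} for the basic properties of semiconcave functions. We recall how the minors of their Hessians are defined as measures (\cite{fu}, \cite{alberti}).

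In a chart, write $u=\Lambda_0|y|^2/2-\phi$ with $\phi$ convex. The graph $\{(y,\xi)\,|\,\xi\in\partial\phi(y)\}$ is parametrized by $z=y+\xi$. The map $z\mapsto y(z)$ is $1$-Lipschitz, and its derivative $J$ is symmetric and nonnegative. The covector $v(z)=(\Lambda_0+1)y(z)-z$ describes $\partial^+u$.

Let $F(y,u,v,X)$ be a linear combination of minors of the matrix $X$ (including the constant $1$), with coefficients continuous in $(y,u,v)$. By Jacobi's identity,
$$\hat F=\det J\cdot F\big(y,u,v,(\Lambda_0+1)\mathrm{Id}-J^{-1}\big)$$
is a linear combination of minors of $J$, so it makes sense for singular $J$. The measure associated to $F$ and $u$ is the image of $\hat F\,\rmd z$ by $y$. We call $\hat F$ its density.

For smooth $u$ this measure is $F(y,u,Du,D^2u)\,\rmd y$. By the weak continuity of minors, it depends continuously on $u$ and on the coefficients, for locally uniform convergence with $\Lambda_0$ fixed. In particular it does not depend on the chart. All this applies to $S[u]$, multiplied by the volume element.

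\begin{lemma}\label{density}
Let $z$ be a point of differentiability of $y$, and set $x=y(z)$, $v=v(z)$ and $W=\operatorname{im}J$. There exist $\gamma>0$ and a symmetric form $Q$ on $W$ with the following properties.
\begin{enumerate}
\item For any continuous symmetric form $L(x,u,v)$, the density of $\cof(L-\nabla^2u)$ is $\gamma\cof(L|_W-Q)$. The cofactor is taken in $W$ and extended by zero; it is zero if $W=0$.
\item All elements of $\partial^+u(x)$ agree on $W$.
\item If a smooth function $f$ touches $u$ from above at $x$ and $\rmd f(x)=v$, then $Q\leqslant\nabla^2f|_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J_0$ be the projection onto $\ker J$, and let $X=(\Lambda_0+1)\mathrm{Id}-J^+$, where $J^+$ is the pseudo-inverse. Let $Q$ be the restriction to $W$ of the covariant Hessian corresponding to the coordinate derivatives $(v,X)$. Replacing $J$ by $J+sJ_0$ replaces the Hessian by $X-J_0/s$ and the determinant by $s^{3-\dim W}\det(J|_W)$. As a quadratic form, $J_0$ is nonnegative with kernel $W$. Letting $s\to0$ gives (1).

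If $v'\in\partial^+u(x)$, then $y$ is constant on the segment from $z$ to $z+v-v'$. So $v-v'\in\ker J$, which is (2).

The function $\phi(y(z))+|\xi(z)|^2/2$ has gradient $\xi(z)$, hence a second order Taylor expansion at $z$. If $\delta y$ and $\delta v$ are the increments between $z$ and $z+h$, this expansion reads
$$u(x+\delta y)-u(x)-v\cdot\delta y=\tfrac12\,\delta v\cdot\delta y+\rmo(|h|^2)=\tfrac12X(Jh,Jh)+\rmo(|h|^2).$$
Comparing with the expansion of $f$ gives (3).
\end{proof}

\subsection{Positivity}

We denote by $S$ the measure $S[t]$ on $\Omega$. We shall also need a measure that detects the singularities of a function. Assume that $u$ is $1$-Lipschitz and that $\nabla^2u\leqslant(\Lambda-1)I$ in the sense of semiconcavity, with $\Lambda\geqslant1$. Let $\cN[u]$ be the measure associated to
$$(1-|\rmd u|^2)\,\la\cof(\Lambda I-\nabla^2u),\Theta\ra.$$
By lemma \ref{density}, its density is nonnegative, and it is positive whenever $|v|<1$ and $W\neq0$.

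\begin{lemma}\label{positive}
The measure $S$ is nonnegative, and it vanishes where $t$ is smooth, in particular near $\Sigma$. On $\{0<t<R\}$ we have
\begin{equation}\label{domination}
\cN[t]\leqslant\left(\frac1{w(t)}+2\Lambda\right)\tr S.
\end{equation}
\end{lemma}

\begin{proof}
Let $p$ be a point of $\Sigma$ closest to $x$, let $\kappa_1,\kappa_2$ be the principal curvatures at $p$, and let $n$ be the velocity at $x$ of the geodesic from $p$. Since a ball of radius $t$ in $\Omega$ touches $\Sigma$ at $p$, we have $\cs(t)-\kappa_j\sn(t)\geqslant0$.

Given $\epsilon>0$, take a surface tangent to $\Sigma$ at $p$ whose second fundamental form at $p$ is smaller by $\epsilon I$. It lies outside $\Omega$ near $p$. The distance $f$ along its normal geodesics is smooth near $x$ and touches $t$ from above. The form $P_f=k(t)(I-n\otimes n)-\nabla^2f$ has kernel $\R n$. The inverses of its other eigenvalues are $\sn(t)(\cs(t)-(\kappa_j-\epsilon)\sn(t))$. They are positive and their sum is $2w(t)+\rmO(\epsilon)$. Where $t$ is smooth we can take $\epsilon=0$ and $f=t$, and (\ref{stress}) gives $S=0$.

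We now use the notations of lemma \ref{density}, and we write $P=k(t)\Theta|_W-Q$ with $\Theta=I-v\otimes v$. The covector $v$ is a convex combination $\sum\lambda_an_a$ of velocities as above, with barriers $f_a$. By (2) and (3), on $W$ we have
$$\Theta=I-n_a\otimes n_a\ \text{ for all }a,\qquad P\geqslant\sum\lambda_aP_{f_a}.$$
Let $E\subset W$ be a subspace on which $\Theta$ is positive definite. Orthogonal projection embeds $(E,\Theta)$ isometrically in each $n_a^\perp$. The function $X\mapsto\tr X^{-1}$ on positive forms is convex and decreasing, and it does not increase under restriction to a subspace. Letting $\epsilon\to0$, we obtain
\begin{equation}\label{key}
P|_E>0,\qquad\tr\big((P|_E)^{-1}\Theta|_E\big)\leqslant2w.
\end{equation}

By (1), the density of $S$ is $\gamma(2w\cof P-P\times\Theta)$, computed in $W$. For a generic unit vector $\xi\in W$, $\Theta$ is positive on $E=W\cap\xi^\perp$. The value of the density on $\xi$ is then
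$$\gamma\det(P|_E)\Big(2w-\tr\big((P|_E)^{-1}\Theta|_E\big)\Big)\geqslant0.$$
Hence $S\geqslant0$.

Assume that $|v|<1$ and $W\neq0$. Then $\dim W\leqslant2$ by (2), and (\ref{key}) holds for $E=W$. Let $1/y_i$ be the eigenvalues of $P$ with respect to $\Theta$, and let $\sigma=\sum y_i\leqslant2w$. In a basis diagonalizing both forms we compute
$$\frac{\la2w\cof P-P\times\Theta,\Theta\ra}{\la\cof P,\Theta\ra}=\frac1\sigma\sum_iy_i(2w-\sigma+y_i)\geqslant2w-\frac\sigma2\geqslant w.$$
On $W$ we have $(1-|v|^2)I\leqslant\Theta\leqslant2wP$, so $(1-|v|^2)(\Lambda I-Q)\leqslant(1+2w\Lambda)P$. In dimension at most two, the cofactor is monotone and homogeneous of degree at most one. Since $\Theta\leqslant I$, this proves (\ref{domination}).
\end{proof}

\subsection{Relation with the flux and the area}

\begin{lemma}\label{identities}
If $Z$ is as in (\ref{firstvar}), then
\begin{equation}\label{fluxid}
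\int\la S,\nabla Z\ra=\sum_j\varphi_j(Y_j).
\end{equation}
If $\zeta$ is a smooth function with compact support in $M$, then
\begin{equation}\label{areaid}
2\int_\Sigma\zeta=\int\zeta\tr S-\int_\Omega\Big(w(t)\big(\nabla^2\zeta(\nabla t,\nabla t)-3\Delta\zeta\big)+e(t,1)\zeta\Big).
\end{equation}
\end{lemma}

\begin{proof}
We work in a large ball. Approximate $t$ in $\Omega$ by smooth, uniformly semiconcave functions $u_\epsilon$ that are equal to $t$ in a fixed collar of $\Sigma$. Let $\theta$ be a smooth convex function equal to $0$ for $s\leqslant1$ and to $s-2$ for $s\geqslant3$. Set $t_\epsilon=\epsilon\,\theta(u_\epsilon/\epsilon)$, extended by zero outside $\Omega$.

In the layer $\{0<t<3\epsilon\}$ the tensor $A$ is bounded and its tangential part is $I+\rmO(\epsilon)$. The only unbounded entry of $B$ is the normal one. So in this layer
$$S[t_\epsilon]=-\epsilon^{-1}\theta''(t/\epsilon)(I-\rmd t\otimes\rmd t)+\rmO(1).$$
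Hence the restriction of $S[t_\epsilon]$ to $\Omega$ converges, as a measure on $M$, to
$$S-(I-\nu\otimes\nu)\area|_\Sigma.$$

Let $\chi$ be a cut-off function equal to $1$ near the compact part of $\bar\Omega$ where $Z$ is not a Killing field. The tensor $S[\chi t_\epsilon]+2HI$ is symmetric, divergence free and compactly supported in $\Omega$. So its pairing with $\nabla Z$ is zero. Letting $\epsilon\to0$ and using (\ref{firstvar}), we get (\ref{fluxid}).

To get (\ref{areaid}), we multiply (\ref{trace}) for $t_\epsilon$ by $\zeta$, integrate by parts over $\Omega$ and let $\epsilon\to0$.
\end{proof}

\section{Area estimates and balancing inequalities}

We use the Klein model $\{y\in\R^3\,|\,|y|<1\}$ of $\h^3$, and the classical projective invariance of Killing's equation. Set $x_0=(1-|y|^2)^{-1/2}$. To a vector field $Z$ we associate the Euclidean field $Z^e$ such that $\la Z,\cdot\ra=x_0^2\,Z^e\cdot\rmd y$. The hyperbolic connection is $D_XX'+\upsilon(X)X'+\upsilon(X')X$ with $\upsilon=\rmd\ln x_0$. Hence
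\begin{equation}\label{klein}
\la\nabla_XZ,X\ra=x_0^2\;D_XZ^e\cdot X.
\end{equation}
In particular $Y$ is a Killing field if and only if $Y^e$ is a Euclidean Killing field. In this case, if $T$ is the unit tangent to the geodesic $(\cA,\cB)$, parametrizing this chord by $\tanh$ gives
\begin{equation}\label{chord}
\la Y,T\ra=\frac{2\,Y^e(\cB)\cdot(\cB-\cA)}{|\cB-\cA|^2}.
\end{equation}

\begin{thm}\label{areathm}
There is a constant $C=C(H)$ such that, for every ball $\mathbf B\subset M$ of radius $1$,
$$(\tr S)(\mathbf B)\leqslant C\,m(\Sigma),\qquad\area(\Sigma\cap\mathbf B)\leqslant C(1+m(\Sigma)).$$
\end{thm}

\begin{proof}
It suffices to prove the first inequality for the ball of radius $1/4$ centred at the origin.

In $\R^3$, let $\phi$ be a mollification of the convex function
$$\max\Big(\tfrac12\sqrt{1+|y|^2},\ T_1\cdot y,\dots,T_N\cdot y\Big),$$
and let $Z=\nabla\phi$. The Hessian of $\phi$ has a universal positive lower bound on the ball, and $Z=T_j$ near the $j$-th end.

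In $\h^3$, let $\phi=|y|^2/2+\sum\beta(|y-\cB|^2/2)$, where $\cB$ runs over the asymptotic boundary of $\Sigma$. Here $\beta$ is convex, has slope $-1$ near $0$ and vanishes outside a small neighbourhood of $0$. Then $\phi$ is convex. Let $Z^e$ be its Euclidean gradient, so that $Z^e=\cB_j$ near $\cB_j$.

In both cases $\varphi_j(Z)=m_j$, by (\ref{endflux}) and (\ref{chord}). The first inequality now follows from (\ref{fluxid}), (\ref{klein}) and $S\geqslant0$. The second one follows from (\ref{areaid}), since $w$ and $e(\cdot,1)$ are bounded on $(0,R)$.
\end{proof}

Recall from \cite{daniel} that the flux through an end of a Bryant surface is encoded linearly by its flux polynomial
$$\Pi_j(X)=2\pi(1-\mu_j^2)\frac{(X-\cA_j)(X-\cB_j)}{\cB_j-\cA_j},$$
where points at infinity are seen as complex numbers. The balancing formula is $\sum\Pi_j=0$. The next theorem refines it; it is not needed in the rest of the paper. The duality argument in its proof comes from the theory of cable webs (\cite{webs}).

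\begin{thm}\label{attraction}
If $\Sigma$ is a Bryant surface, then the points $\cB_j$ are distinct and there exist numbers $\varepsilon_{jl}=\varepsilon_{lj}\geqslant0$ such that
$$\Pi_j(X)=2\pi\sum_{l\neq j}\varepsilon_{jl}\frac{(X-\cB_l)(X-\cB_j)}{\cB_j-\cB_l}.$$
In particular $1-\mu_j^2=\sum_l\varepsilon_{jl}$, so each weight is at most the sum of the others.
\end{thm}

\begin{proof}
In the half-space model, an end at $\infty$ is a vertical graph with upward mean curvature vector (\cite{toubiana}). So $\Omega$ lies just above it and not just below it. This cannot hold for two consecutive graphs, hence the $\cB_j$ are distinct.

Return to the Klein model. By (\ref{endflux}) and (\ref{chord}), $\varphi_j(Y)=F_j\cdot Y^e(\cB_j)$ for some $F_j\in\R^3$. Let $a_j\in\R^3$ satisfy $(a_j-a_l)\cdot(\cB_j-\cB_l)>0$ for $j\neq l$. For small $\lambda>0$, the map equal to $y\mapsto y-\lambda a_j$ on a small ball around each $\cB_j$ is $1$-Lipschitz. By Kirszbraun's theorem it has a $1$-Lipschitz extension $\Phi$ to $\R^3$. Let $Z^e$ be a mollification of $(\mathrm{Id}-\Phi)/\lambda$. Then $D_XZ^e\cdot X\geqslant0$ and $Z^e=a_j$ near $\cB_j$. So (\ref{fluxid}) gives $\sum F_j\cdot a_j\geqslant0$.

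Replacing $a_j$ by $a_j+\epsilon\cB_j$, we see that the same holds when the inequalities on the $a_j$ are not strict. By Farkas' lemma, $F_j=\sum_l\lambda_{jl}(\cB_j-\cB_l)$ with $\lambda_{jl}=\lambda_{lj}\geqslant0$. By (\ref{chord}), $\varphi_j$ is the sum of the fluxes of ends with axes $(\cB_l,\cB_j)$ and weights $\pi\varepsilon_{jl}=\lambda_{jl}|\cB_j-\cB_l|^2/2$.
\end{proof}

\section{Surfaces of small flux}

\subsection{Convergence to a packing}

Our Busemann functions increase towards their centre.

\begin{prop}\label{limit}
Assume that $m(\Sigma_i)\to0$, and fix $o\in M$. After passing to a subsequence, we are in one of the following cases:
\begin{itemize}
\item[(a)] $t_i\to t$ locally uniformly, the components of $\Omega=\{t>0\}$ form a packing, $\Omega_i\to\Omega$ locally in $L^1$, and the area measure of $\Sigma_i$ converges to that of $\partial\Omega$;
\item[(b)] $R=\infty$, $t_i(o)\to\infty$, and $t_i-t_i(o)$ converges locally uniformly to a Busemann function.
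\end{itemize}
\end{prop}

\begin{proof}
The $t_i$ are $1$-Lipschitz. If $t_i(o)$ is bounded, let $u=t$ be a limit of the $t_i$ and let $U=\{0<t<R\}$. Otherwise, let $u$ be a limit of $t_i-t_i(o)$ and let $U=\h^3$. In this second case we define $S[u]$ by (\ref{stress}) with the limit values $k=1$ and $w=1/2$.

On compact subsets of $U$, the $t_i$ are uniformly semiconcave and $w(t_i)$ is bounded below. So theorem \ref{areathm} and lemma \ref{positive} give $S[u]=0$ and $\cN[u]=0$ in $U$.

We claim that $u$ is differentiable in $U$. The set $\partial^+u(x)$ is the convex hull of unit covectors, each of which is the final velocity of a segment along which $u$ increases with unit speed. Indeed such segments exist at points of differentiability, as limits of those of the $t_i$, and $\partial^+u(x)$ is the convex hull of the limits of nearby differentials. So if $u$ is not differentiable at $x$, then $\partial^+u(x)$ meets the open unit ball.

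Since $\cN[u]=0$, in a chart we have $J=0$ almost everywhere on the open set $\{z\,|\,|v(z)|<1\}$. So $y$ is locally constant there. On $\{y=x\}$ the map $z\mapsto v(z)$ is the restriction of an affine bijection. Hence $\partial^+u(x)$ is open, as well as closed, in the open unit ball, and it is the whole ball. Thus $u=u(x)-r$ near $x$, where $r=\dist(\cdot,x)$. Off $x$ we then have $P=p\,\Theta$ with $p\geqslant1/r$, and
$$S[u](\nabla r,\nabla r)=2p(wp-1).$$
This is positive for small $r$, a contradiction. The claim is proved.

Hence $u$ is $C^1$ in $U$ with $|\rmd u|=1$, and its gradient lines are geodesics. They can be continued until $t=R$, or for ever if $R=\infty$.

Suppose that $t_i(o)$ is bounded. Each component of $\Omega$ then contains an $H$-ball $\mathbf B$ such that $t\geqslant t_{\mathbf B}:=\dist(\cdot,\partial\mathbf B)$ in $\mathbf B$, with equality along a radius. Let $h(s)$ be the mean curvature of $\{t_{\mathbf B}=s\}$, which is nondecreasing in $s$. Laplacian comparison gives $\Delta t_i\leqslant-2h(t_i)$. In the limit, $\Delta t\leqslant-2h(t_{\mathbf B})=\Delta t_{\mathbf B}$ away from the centre of $\mathbf B$. By the strong maximum principle $t=t_{\mathbf B}$ in $\mathbf B$, so the component is $\mathbf B$. If $t_i(o)\to\infty$, the same argument with the Busemann function of a gradient line gives (b).

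It remains to prove the last two assertions of (a). By theorem \ref{areathm} the areas are locally bounded. The Jacobian of the normal exponential map is at most $(\cs-H\sn)^2$ up to the cut locus. So in a given compact set the volume of $\{0<t_i<\delta\}$ is $\rmO(\delta)$, uniformly in $i$. Hence $\Omega_i\to\Omega$ locally in $L^1$. By semiconcavity, $\nabla t_i\to\nabla t$ almost everywhere in $\Omega$. So the right hand side of (\ref{areaid}) converges to the same expression for $\Omega$ with $S=0$. By (\ref{areaid}) applied to each $H$-ball, this limit is $2\int_{\partial\Omega}\zeta$.
\end{proof}

In case (a), the monotonicity formula shows that $\Sigma_i\to\partial\Omega$ locally in the Hausdorff sense. By Allard's theorem (\cite{allard}), the convergence is smooth and has multiplicity one away from the points of contact.

\subsection{The points of contact}

Let $o$ be a point of contact in case (a), and let $\mathbf P$ be the totally geodesic plane tangent to both $H$-balls at $o$. We give coordinates $(x,s)$ to the image of $x\in\mathbf P$ by the translation of length $s$ along the normal at $o$. Vertical translations are then isometries. Let $D(a,r)$ denote the disks of $\mathbf P$, and let $\cZ=\bar D(o,\delta)\times[-\delta,\delta]$ with $\delta$ small.

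\begin{prop}\label{neck}
After passing to a subsequence, we are in one of the following cases:
\begin{itemize}
\item $\Sigma_i\cap\cZ$ consists of two graphs over $\bar D(o,\delta)$, which converge smoothly;
\item $\Sigma_i\cap\cZ$ is an annulus. It consists of two graphs of slope at most $1$ outside a disk of radius $d_i\to0$, and its magnification by $1/d_i$ over this disk converges smoothly, with multiplicity one, to a catenoid.
\end{itemize}
\end{prop}

\begin{proof}
We write $\Sigma$ for $\Sigma_i\cap\cZ$, drop the index $i$ and pass to subsequences freely. The limit has density $2$ at $o$. So, by monotonicity, for every $\epsilon>0$ and for large $i$, we have
\begin{equation}\label{ratio}
\area(\Sigma\cap\mathbf B)\leqslant(2+\epsilon)\pi r^2
\end{equation}
for all balls $\mathbf B$ of radius $r$ contained in a small fixed neighbourhood of $o$.

\smallskip
\emph{Step 1: comparison with graphs.}
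The boundary of $\Sigma$ consists of an upper and a lower curve, which converge smoothly. By the implicit function theorem, they bound graphs $f^+$ and $f^-$ of mean curvature $H$ (upwards and downwards respectively), which converge smoothly to the boundaries of the two $H$-balls.

We shall use the following principle, and its analogue for $f^-$.
\begin{quote}
$(*)$ If $\Sigma$ lies below $f^++\tau$ over the boundary of a disk, where $\tau$ is a constant, then it does so over the whole disk.
\end{quote}
Otherwise a higher translate would touch $\Sigma$ from above at an interior point. The vertical segment above this point lies in $\Omega$, so the mean curvature vectors agree there. This contradicts the maximum principle.

The surface $\Sigma$ has no closed component, as $\delta$ is small. Suppose that the two boundary curves lie in different components. Each component separates the top of $\cZ$ from its bottom, so it can be compared with translates of $f^\pm$ from both sides. It is therefore the graph of $f^\pm$, and we are in the first case. From now on $\Sigma$ is connected.

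\smallskip
\emph{Step 2: choice of the scale.}
Call a disk $D(a,d)$ with $a\in D(o,\delta/2)$ admissible if, outside it, $\Sigma$ consists of two graphs $u^+>u^-$ of slope at most $1$. Since $\Sigma$ is smooth and connected, the infimum of the admissible radii is positive. Choose an admissible disk whose radius $d$ is less than $3/2$ times this infimum. Then $d\to0$ and $a\to o$.

Over $\partial D(a,2d)$ we have $u^+-u^-=\rmO(d)$. Otherwise, $\Sigma$ being connected, it would have a point at mid-height such that the ball of radius $Ld$ around it meets $\Sigma$ only over $D(a,d)$, with $L$ arbitrarily large. By (\ref{ratio}) the area in this ball is $\rmO(Ld^2)$, whereas by monotonicity it is at least a constant times $L^2d^2$. By $(*)$, the part of $\Sigma$ over $D(a,2d)$ therefore has diameter $\rmO(d)$.

\smallskip
\emph{Step 3: shape of the two sheets at scale $d$.}
The function $\psi=u^+-f^+$ satisfies a linear uniformly elliptic equation with bounded coefficients and no zero order term. It is nonpositive and vanishes on $\partial D(o,\delta)$. So its maximum on $\partial D(a,r)$ is nondecreasing in $r$ by $(*)$, and so is its minimum, by the maximum principle.

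Let $\lambda^+$ be the oscillation of $\psi$ on $D(a,4d)\setminus D(a,2d)$. Then $\lambda^+=\rmO(d)$, and $\lambda^+>0$ because $\Sigma$ is connected. Let $\psi_0$ be the minimum of $\psi$ on $\partial D(a,2d)$. The function $(\psi-\psi_0)/\lambda^+$ is nonnegative outside $D(a,2d)$ and at most $1$ inside $D(a,4d)$. We magnify by $1/d$ about $a$. By Harnack's inequality, this function converges smoothly on $\{|x|>1\}$ to a nonconstant function $\omega^+$. The limit is nonnegative for $|x|\geqslant2$ and its maximum on circles is nondecreasing.

If $\lambda^+/d\to0$, then $\omega^+$ is harmonic. Otherwise, a multiple of $\omega^+$ is a minimal graph of bounded slope. In both cases (see \cite{bers}, \cite{schoen}), $\omega^+$ is a nonnegative multiple of $\ln|x|$ plus a function that has an expansion in powers of $1/|x|$. A bounded solution on an exterior domain attains its supremum on the boundary circle, so the coefficient of the logarithm is not zero. Treating $f^--u^-$ in the same way, we obtain
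\begin{equation}\label{expansion}
\omega^\pm(x)=\alpha^\pm\ln|x-q^\pm|+\mathrm{const}+\rmO(|x|^{-2}),\qquad\alpha^\pm>0,
\end{equation}
where the gradient of the error is $\rmO(|x|^{-3})$. Let $\mathbf F^+$ be the graph of $f^++\psi_0$, and define $\mathbf F^-$ likewise. At scale $d$, the sheets lie at distance $\rmO(\lambda^\pm)$ from the surfaces $\mathbf F^\pm$. These surfaces have bounded geometry and are umbilical in the limit.

\smallskip
\emph{Step 4: balancing.}
We compute the outward flux of a Killing field $Y$ through the curve of each sheet that lies over $\partial D(a,Ld)$. The sum of these two fluxes is zero.

The flux through the corresponding curve of $\mathbf F^\pm$ vanishes, since that curve bounds a disk. Let $\phi^\pm$ be the component of $Y$ along the mean curvature normal of $\mathbf F^\pm$. For a displacement with normal component $\varsigma$, the first variation of the flux is
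\begin{equation}\label{green}
\oint(\phi^\pm\partial_\eta\varsigma-\varsigma\,\partial_\eta\phi^\pm).
\end{equation}
The remainder is bounded by a constant times
\begin{equation}\label{remainder}
\oint\Big(|Y||\nabla\varsigma|^2+(|Y|+|\nabla Y|)\,|\varsigma|\,(|\varsigma|+|\nabla\varsigma|)\Big).
\end{equation}

First take fields $Y$ that converge after magnification to a Euclidean Killing field. Its vertical component is an affine function $\ell(x)$. We claim that the flux divided by $\lambda^\pm$ tends to $\pm2\pi\alpha^\pm\ell(q^\pm)$. If $\lambda^\pm/d\to0$, this follows from (\ref{expansion}) and (\ref{green}), since (\ref{remainder}) is $\rmO((\lambda^\pm)^2/d)$. Otherwise it is the usual expression of the force and the torque of a catenoidal minimal end. Hence
$$\frac{\alpha^+\lambda^+}{\alpha^-\lambda^-}\to1,\qquad q^+=q^-=:q.$$
We set $\lambda=\lambda^+$. Let $p^\pm$ be the points of $\mathbf F^\pm$ over the point corresponding to $q$.

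Next let $Y$ be a unit translation along a geodesic tangent to $\mathbf F^+$ at $p^+$, so that $\phi^+(p^+)=0$. We claim that
\begin{equation}\label{tilt}
\phi^-(p^-)=\rmo(d+\lambda/d).
\end{equation}
This is clear if $\lambda/d$ has a positive limit, so assume that $\lambda=\rmo(d)$. On $D(a,Ld)$ the function $\phi^\pm$ is affine, with bounded slope, up to $\rmO(d^2)$. So for fixed $L$ the integral (\ref{green}) equals
$$2\pi\alpha^\pm\lambda^\pm(1+\rmo(1))\,\phi^\pm(p^\pm)+\rmo(\lambda d).$$
The remainder (\ref{remainder}) is at most $C\lambda^2/(Ld)+\rmo(\lambda d)$, with $C$ independent of $L$. Summing the two fluxes, we get $|\phi^-(p^-)|\leqslant C'\lambda/(Ld)+\rmo(d)$. Since $L$ is arbitrary, (\ref{tilt}) follows.

\smallskip
\emph{Step 5: reflection.}
We now use Fermi coordinates over the totally geodesic plane tangent to $\mathbf F^+$ at $p^+$, with origin $p^+$. After magnification, this change of coordinates tends to a translation. At scale $d$, (\ref{tilt}) shows that $\mathbf F^\pm$ is the graph of
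$$\mathrm{const}\pm H|x|^2/2+\rmo(\lambda+d^2).$$
Let $\tilde u^\pm$ be the new heights of the sheets. Then $\pm(\tilde u^\pm(dx)-\mathrm{const})/(\lambda+d^2)$ converges smoothly, for $|x|\geqslant L_0$, to
$$U^\pm(x)=\alpha\big(\ln|x|+\rmO(|x|^{-2})\big)+\beta|x|^2,\qquad\alpha,\beta\geqslant0,\quad\alpha+\beta>0.$$
We choose $L_0$ so that the term $\rmO(|x|^{-2})$ is less than $1/4$. By $(*)$, the two normalized heights of the part of $\Sigma$ over $\{|x|\leqslant L_0\}$ are bounded above by a constant $C_0$.

Fix $\epsilon>0$. Let $\mathbf e$ be a horizontal unit vector and let $\tau\geqslant\epsilon$. Let $|x|=L$ with $x\cdot\mathbf e>\tau$, and let $x^*$ be the reflection of $x$ in the line $\{x\cdot\mathbf e=\tau\}$. Then $|x|^2-|x^*|^2\geqslant2\epsilon|x-x^*|$. If $L$ is large enough, depending on $\epsilon$, we have the following inequalities.
\begin{itemize}
\item If $|x^*|\geqslant L/2$, then
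$$U^\pm(x)-U^\pm(x^*)\geqslant\Big(\alpha\frac{\epsilon}{L^2}-\alpha\frac{C}{L^3}+2\beta\epsilon\Big)|x-x^*|,$$
and the coefficient is positive.
\item If $L_0\leqslant|x^*|\leqslant L/2$, then $U^\pm(x)-U^\pm(x^*)\geqslant\alpha(\ln2-\frac12)+\frac34\beta L^2>0$.
\item $U^\pm(x)>C_0+1$.
\end{itemize}
These strict inequalities persist for large $i$. So, for the part of $\Sigma$ over $\{|x|\leqslant L\}$, every reflected boundary point lies in the open set $\Omega$. Moreover, the surface is never orthogonal to the plane of reflection at a boundary point.

We can thus apply Alexandrov reflection as in \cite{schoen}, moving the vertical plane from $\tau=L$ to $\tau=\epsilon$. A first contact cannot involve the boundary. At an interior contact, the maximum principle would give a component of the cap whose reflection lies in $\Sigma$. This component could not reach the boundary, so together with its reflection it would form a closed component of $\Sigma$, which is impossible. Hence the reflected caps of $\Omega$ remain in $\Omega$, and
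\begin{equation}\label{monotone}
\la\nu,Y_{\mathbf e}\ra<0\quad\text{on }\Sigma\cap\{|x|<L,\ x\cdot\mathbf e>\epsilon\},
\end{equation}
where $Y_{\mathbf e}$ is the translation that moves the planes.

\smallskip
\emph{Step 6: conclusion.}
The function in (\ref{monotone}) is a Jacobi field, so these caps are stable. Since $\mathbf e$ and $\epsilon$ are arbitrary, the curvature estimate for stable surfaces (\cite{rst}) shows that the magnified surfaces converge smoothly away from the axis $\{x=0\}$. By (\ref{ratio}), the limit is a stationary varifold with density at most $2$ at infinity. By (\ref{monotone}), the horizontal part of its normal is radial, so it is rotationally symmetric.

Suppose that $\lambda/d\to0$. Then the two sheets converge to horizontal planes. By analytic continuation the limit contains these planes, counted twice if they coincide, and the density bound leaves room for nothing else. So for large $i$ there is an admissible disk of radius $d/2$. This contradicts the choice of $d$.

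Hence $\lambda/d$ has a positive limit, and the upper sheet converges to an end of a catenoid. The limit contains this catenoid and, by the density bound, nothing else. By Allard's theorem the convergence is smooth everywhere, with multiplicity one. So the part of $\Sigma$ over $D(a,Ld)$ is an annulus for large $L$, and the rest consists of two annular graphs.
\end{proof}

\subsection{The structure theorem}

\begin{defn}
Let $\eta>0$ be small. We say that $\Sigma$ is an $\eta$-desingularized packing if, for every ball of radius $1/\eta$, there is a packing such that the following holds in this ball.
\begin{itemize}
\item Outside the $\eta$-neighbourhoods of the points of contact, $\Sigma$ is a normal graph of $C^2$ norm less than $\eta$ over the boundary of the packing.
\item In each of these neighbourhoods, $\Sigma$ is either a pair of disks that extend this graph with the same bound, or a neck. A neck is an annulus made of two graphs joined by a piece which, after magnification, is $\eta$-close in $C^2$ to the central part of a catenoid.
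\end{itemize}
\end{defn}

\begin{thm}\label{structure}
Let $M=\R^3$ and $H>0$, or $M=\h^3$ and $H\geqslant1$. For every small $\eta>0$ there exists $\varepsilon=\varepsilon(\eta,H)>0$ with the following property. Every connected properly embedded surface of finite topology and mean curvature $H$ with $m(\Sigma)<\varepsilon$ is an $\eta$-desingularized packing.
\end{thm}

\begin{proof}
Otherwise there is a sequence with $m(\Sigma_i)\to0$ for which the conclusion fails in some ball. After isometries, this ball is fixed. In case (b) of proposition \ref{limit}, the ball eventually misses $\Sigma_i$, and we take the empty packing. In case (a), we take the limit packing and apply proposition \ref{neck} at the finitely many relevant points of contact. In both cases we get a contradiction.
\end{proof}

When $R<\infty$, this already describes $\Sigma$ globally: it is a union of almost round spheres of radius $R$, two of which are joined by at most one neck.

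\section{Geometric applications to Bryant surfaces}

A surface that is locally close to horospheres could be a very large sphere, or could have several ends. Case (b) of proposition \ref{limit} allows us to exclude this.

\begin{thm}\label{global}
There is a universal constant $C$, and for every small $\eta>0$ there is $\varepsilon>0$, with the following property. Let $\Sigma$ be a connected properly embedded Bryant surface of finite genus $g$, with $N$ ends whose growths satisfy
$$\sum_{j=1}^N(1-\mu_j)<\varepsilon.$$
Then $\Sigma$ is an $\eta$-desingularized horosphere packing. Removing its necks leaves exactly $N$ components, each of which is a plane with finitely many holes and contains one end. Each neck joins two different components, and two components are joined by at most one neck. Moreover
$$g\leqslant\min\left(\frac{(N-1)(N-2)}2,\,CN\right).$$
\end{thm}

\begin{proof}
Since $1-\mu^2\leqslant2(1-\mu)$, we have $m(\Sigma)<2\pi\varepsilon$, so theorem \ref{structure} applies. There are finitely many necks, because $\Sigma$ has finite total curvature.

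Let $\tilde t$ be the average of $t$ against a fixed smooth radial kernel supported in a ball of radius $1/4$. The average of a Busemann function is a Busemann function. So, by proposition \ref{limit}, for small $\varepsilon$ the function $\tilde t$ is $C^2$-close to a Busemann function near every point where $t\geqslant1$. The level sets $\{\tilde t=s\}$ with $s\geqslant2$ thus have principal curvatures close to $1$. In particular, each component $D$ of $\{\tilde t\geqslant2\}$ is convex.

The flow of $\nabla\tilde t/|\nabla\tilde t|^2$ identifies $D$ with $\partial D\times[2,\infty)$, so $\partial D$ is connected. It contracts the level sets exponentially, and these have bounded geometry. Hence every loop of $\partial D$ is contractible and $\partial D$ is not compact. So $\partial D$ is a plane.

Cut out each neck at distance $r_0/4$ from its centre, and fill the two holes with disks that are $C^2$-close to the horospheres. Following the inward normal geodesics, we map the resulting surface to $\{\tilde t=2\}$. This map moves points by less than $3$. In any ball of radius $10$, it is $C^1$-close to the corresponding map for a packing. So it is a diffeomorphism. Hence the components of $\Sigma$ minus its necks are planes with holes, in bijection with the sets $D$. Each has one end, so there are $N$ of them. If there are $E$ necks, then
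$$g=E-N+1.$$

Let $y$ be the centre of a neck, and let $D$ and $D'$ be the sets on its two sides. In the ball of radius $10$ around $y$, they contain pieces close to two horoballs, lying at distance about $2$ from $y$ in opposite directions. Since $y\notin D$ and $D$ is convex, $D\neq D'$. The function $\dist(\cdot,D)^2+\dist(\cdot,D')^2$ is convex. As for two horoballs, it is larger on the sphere of radius $r_0/4$ around $y$ than at $y$. So its minimum is attained only inside this sphere, and no other neck joins $D$ to $D'$. Thus $E\leqslant N(N-1)/2$.

Finally fix $o\in\h^3$. By convexity and the local description, $D$ and $D'$ are contained in two opposite cones with vertex $y$ and half-angle $\pi/4$. One of these cones makes an angle of at least $\pi/4$ with the direction of $o$. By the hyperbolic law of cosines, the corresponding set, say $D$, satisfies
$$\dist(o,D)\geqslant\dist(o,y)-C_1,$$
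where $C_1$ is universal. We assign the neck to $D$. Since $D$ is convex and $\dist(y,D)\leqslant3$, the law of cosines again shows that $y$ lies within a universal distance of the point of $D$ closest to $o$. The necks are at mutual distance at least $r_0/2$, so at most $C$ of them are assigned to each $D$. Hence $E\leqslant CN$.
\end{proof}

\begin{rem}
Traizet (\cite{traizet}) has shown that every connected packing of $N$ horospheres with $E$ points of contact is a limit of embedded Bryant surfaces with $N$ ends and genus $E-N+1$. Since four horospheres can be mutually tangent, the bound $(N-1)(N-2)/2$ is sharp for $N\leqslant4$. Thus, as the total growth tends to zero, the largest possible genus is $1$ with three ends and $3$ with four ends.
\end{rem}

\begin{rem}
The constant $\varepsilon$ comes from a compactness argument and is not explicit. We do not know whether a surface as in theorem \ref{global} is determined by the asymptotic boundaries and the growths of its ends when $N\geqslant3$.
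\end{rem}

\end{document}
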